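\documentclass{amsart}

\usepackage{amsmath,amssymb,mathtools,enumitem}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ul}{\mathrm{ul}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\lin}{\mathrm{lin}}
\newcommand{\Err}{\mathrm{Err}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fatp}{\widetilde{P}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\norm}[1]{\lVert#1\rVert}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}

\numberwithin{equation}{section}
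\allowdisplaybreaks

\begin{document}

\title{KdV on a rough sea}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Korteweg--de Vries equation on the line has a Green solution that is uniformly locally square integrable in spacetime, on a prescribed time interval, if and only if the Airy evolution of the initial data is uniformly locally square integrable there. The solution is unique and depends continuously on the data. No spatial asymptotics are assumed.

In particular, KdV is globally well-posed in a Banach space that contains $H^{-1}(\R)+H^s_{\ul}(\R)$ for every $s>0$. This fails at $s=0$: generic almost periodic data admit no bounded solution on any time interval. We also prove global well-posedness for $H^{-1}(\R)$ perturbations of an arbitrary background in $H^s_{\ul}(\R)$, $s>\frac52$, which extends a theorem of Laurens on step-like backgrounds.
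\end{abstract}

\maketitle

\section{Introduction}

This paper concerns real solutions of the Korteweg--de Vries (KdV) equation
\begin{equation}\label{eq:kdv}
\frac{d}{dt}u=-u'''+6uu'
\end{equation}
on the line, where primes denote derivatives in $x$. For decaying or periodic data the Cauchy problem is well understood. The theory begins with Bona and Smith~\cite{BS} and culminates in global well-posedness in $H^{-1}(\R/\mathbb{Z})$, due to Kappeler and Topalov~\cite{KT}, and in $H^{-1}(\R)$, due to Killip and Vi\c{s}an~\cite{KV}.

Much less is known for other data, because the conserved quantities are then infinite. Laurens~\cite{Ltide} proved that KdV is globally well-posed in $W+H^{-1}(\R)$ for the step $W(x)=c_1\tanh(x)+c_2$, which models a tide. Our aim is to remove all assumptions on the shape of the data at infinity, and to determine exactly which data can be evolved.

We write $H^s_{\ul}$ for the uniformly local Sobolev spaces, normed by $\sup_y\norm{\chi_0(\cdot-y)f}_{H^s}$. Throughout, $\chi_0:\R\to[0,1]$ is smooth, equals $1$ on $[-1,1]$, and is supported in $[-2,2]$. For a compact time interval $J$ we set
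\[
\norm{u}_{Y(J)}^2:=\sup_{y\in\R}\int_J\int_y^{y+1}|u(t,x)|^2\,dx\,dt .
\]
Finiteness of this norm is the translation invariant way of asking that the nonlinearity in~\eqref{eq:kdv} make sense. Let $g(x;\kappa,u)$ be the diagonal Green's function of $-\partial^2+u+\kappa^2$. It is constructed in Section~\ref{sec:green} for $u\in H^{-1}_{\ul}$ and large $\kappa$.

\begin{dfn}\label{dfn:sol}
A \emph{solution} of KdV on an open interval $I$ is a real $u\in C(I;H^{-1}_{\loc})$ with the following properties on each compact interval $J\subset I$. The norms $\sup_{t\in J}\norm{u(t)}_{H^{-1}_{\ul}}$ and $\norm{u}_{Y(J)}$ are finite. In the sense of distributions, $u$ satisfies~\eqref{eq:kdv} and, for all sufficiently large $\kappa$,
\begin{equation}\label{eq:green}
\frac{d}{dt}\,\frac{1}{g(\kappa,u)}=\bigg(\frac{2u-4\kappa^2}{g(\kappa,u)}\bigg)' .
\end{equation}
\end{dfn}

The identity~\eqref{eq:green} is the one used by Killip, Murphy, and Vi\c{s}an~\cite{KMV} to define Green solutions. It holds automatically for distributional solutions in $L^\infty_tL^2_{\ul}$, and so for all bounded ones; see Lemma~\ref{lem:auto}. Our main result says that the solvability of KdV is decided by the Airy evolution $u_{\lin}(t):=e^{-t\partial^3}u_0$.

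\begin{thm}\label{thm:main}
Let $u_0$ be a real tempered distribution and let $I\ni0$ be an open interval, bounded or not.
\begin{enumerate}[label=(\roman*)]
\item KdV has a solution on $I$ with $u(0)=u_0$ if and only if
\begin{equation}\label{eq:airy}
\norm{e^{-t\partial^3}u_0}_{Y(J)}<\infty\quad\text{for every compact interval }J\subset I .
\end{equation}
\item There is at most one such solution.
\item Suppose that the Airy evolutions of real data $u_{0,n}$ are bounded in each $Y(J)$ and converge to $u_{\lin}$ in $L^2_{\loc}(I\times\R)$. Then the corresponding KdV solutions converge to $u$ in $L^2_{\loc}(I\times\R)$ and in each $C(J;H^{-1}_{\loc})$. Every $u_0$ obeying~\eqref{eq:airy} is a limit of Schwartz data in this sense.
\end{enumerate}
\end{thm}

Condition~\eqref{eq:airy} is easy to verify. Let $P_N$, $N=1,2,4,\dots$, be the inhomogeneous Littlewood--Paley projections, and let $w_N(x):=\jb{x/N^2}^{-1}$. Let $X$ be the Banach space of real distributions $f$ for which
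\begin{equation}\label{eq:X}
\norm{f}_X^2:=\sup_{y\in\R}\ \sum_N N^{-2}\norm{w_N(\cdot-y)P_Nf}_{L^2}^2
\end{equation}
is finite and the series converges uniformly in $y$. By H\"older's inequality, the $N$th term is $O(N^{-4/p}\norm{P_Nf}_{L^p}^2)$ for $2\le p\le\infty$. It is also $O(\norm{P_Nf}^2_{L^2_{\ul}})$. Hence $X$ contains all finite sums of elements of
\[
H^{-1}(\R),\qquad H^s_{\ul}\ \ (s>0),\qquad L^p\ \ (1\le p<\infty),\qquad B^{-2/p}_{p,2}\ \ (2\le p\le\infty),
\]
and of periodic $L^2_{\loc}$ functions with arbitrary periods. In particular, it contains every bounded H\"older continuous function.

\begin{thm}\label{thm:X}
KdV is globally well-posed in $X$: each $u_0\in X$ has a unique solution on $\R$, and $(t,u_0)\mapsto u(t)$ is continuous from $\R\times X$ to $X$. Moreover, if $s>0$, $r<s-1$, and $T>0$, then the data-to-solution map from $H^s_{\ul}$ to $C([-T,T];H^r_{\ul})$ is continuous and maps bounded sets to bounded sets.
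\end{thm}

For slightly smoother backgrounds, a perturbation in $H^{-1}(\R)$ remains in $H^{-1}(\R)$.

\begin{thm}\label{thm:tide}
Let $V_0\in H^s_{\ul}$ be real, $s>\frac52$, and let $V(t)$ be the solution with data $V_0$. For real $q_0\in H^{-1}(\R)$, write the solution with data $V_0+q_0$ as $V(t)+q(t)$. Then $(t,q_0)\mapsto q(t)$ is continuous from $\R\times H^{-1}(\R)$ to $H^{-1}(\R)$.
\end{thm}

The case $V_0=W$ is the main theorem of~\cite{Ltide}. The solutions are the same, since both depend continuously on $q_0$ and, by uniqueness, they agree when $q_0$ is smooth.

One might hope that all bounded data can be evolved. The necessity of~\eqref{eq:airy} shows that this is false, and that the embeddings listed above are sharp. Recall that a property holds \emph{generically} if it fails only on a meager set.

\begin{cor}\label{cor:none}
Generic data in each of the following real Banach spaces admit no solution on any open interval containing $0$, and in particular no bounded distributional solution:
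\begin{enumerate}[label=(\roman*)]
\item $C_0(\R)$, $L^\infty(\R)$, and the Bohr almost periodic functions;
\item $H^s_{\ul}$ with $s\le0$;
\item $B^s_{p,q}$ with $2\le p\le\infty$, when $s<-\frac2p$, or $s=-\frac2p$ and $q>2$.
\end{enumerate}
\end{cor}

These results have limits. Solutions that are not locally square integrable lie outside Definition~\ref{dfn:sol}. Thus we do not recover the periodic solutions of~\cite{KT} below $L^2$ or the white noise solutions of~\cite{KMV}, and Corollary~\ref{cor:none} says nothing about such weaker notions of solution. We do not know whether~\eqref{eq:green} follows from the other conditions in Definition~\ref{dfn:sol}. We do not claim that $\frac52$ is optimal in Theorem~\ref{thm:tide}.

We now compare with earlier work. The proof in~\cite{Ltide} rests on a general criterion of Laurens~\cite{Lexotic}. That criterion requires $W^{4,\infty}$ bounds for the background under the commuting flows of~\cite{KV}, which must be checked for each class of backgrounds. Palacios~\cite{Pal} treats $H^s$ perturbations of bounded backgrounds that solve the equation up to a localized error, globally for $s\ge1$. Grudsky and Rybkin~\cite{GR} allow very general behavior at $-\infty$, for positive times, but require decay at $+\infty$. For quasiperiodic data there are local results of Tsugawa~\cite{Tsu} and Schippa~\cite{Sch}, and global results for small analytic data~\cite{DG,BDGL}.

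The closest existence results come from Kotani's construction of the KdV flow from Weyl functions~\cite{Kot}, which covers sufficiently smooth ergodic data. Zhang~\cite{Zha} showed that it yields a global classical solution for all data in $W^{5,\infty}$. Kong, Kotani, and Zhang~\cite{KKZ} extended it to certain smooth data that are unbounded below; such data are not covered here. Theorem~\ref{thm:X} lowers the five derivatives of~\cite{Zha} to any positive number, and it gives classical solutions for data in $H^s_{\ul}$, $s>\frac92$. For the defocusing cubic NLS, Klaus~\cite{Kla} recently proved global well-posedness in the modulation space $M^{\infty,1}$, using a microscopic conservation law on large spatial windows.

Chapouto, Killip, and Vi\c{s}an~\cite{CKV} proved that bounded solutions are unique. They also found almost periodic data whose Airy evolution concentrates infinite $L^2$ norm, and they left open whether the KdV solution issuing from a sum of two incommensurate square waves is global. Theorem~\ref{thm:X} continues that solution globally in $X$, while Corollary~\ref{cor:none} shows that concentration also obstructs the nonlinear flow. Theorem~\ref{thm:main}(ii) and Lemma~\ref{lem:auto} give unconditional uniqueness in $L^\infty_tL^2_{\ul}$. This contains the uniqueness theorem of~\cite{CKV}, as well as those in $C_tL^2$ on the line~\cite{Zho} and the circle~\cite{BIT}. In the decaying class $C_tH^{-1}(\R)$, Ouyang~\cite{Ouy} recently proved uniqueness of Green solutions, building on~\cite{KKL}; he also showed that the $Y(J)$ bound is automatic there.

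Our method is guided by the following picture. Waves of frequency $N$ travel at speed $\sim N^2$, so a fixed observer sees those that start within a distance $\sim N^2$. We follow their $H^{-1}$ mass using the microscopic conservation law of~\cite{KV}, at complex parameters $|\kappa|\lesssim N$. The Helffer--Sj\"ostrand formula~\cite{HS} lets us superpose these laws so that the quadratic part of the density is any prescribed phase space observable, while the uncontrolled term $3u^2$ in the current cancels. (Superposition in the spectral parameter was used by Koch and Tataru~\cite{KoT} to build conserved Sobolev energies.) Because $H^{-1}$ is subcritical, the cubic and higher terms gain a power of $N$, and so they can be summed over dyadic $N$. Thus KdV and Airy distribute their mass in phase space in the same way, up to a summable error. Kato's local smoothing argument~\cite{Kat}, run in both directions, converts this into Theorem~\ref{thm:main}(i).

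We do not use commuting flows. Continuity follows from compactness and uniqueness. Our proof of uniqueness adapts Bennewitz's proof of the Borg--Marchenko theorem~\cite{Ben} to the time variable.

Section~\ref{sec:green} constructs the diagonal Green's function and estimates the associated density and current. Section~\ref{sec:transport} proves the transport estimate. In Section~\ref{sec:apriori} we deduce \emph{a priori} bounds and equicontinuity. Uniqueness is proved in Section~\ref{sec:unique}, and the results above are assembled in Section~\ref{sec:wp}.

\section{Diagonal Green's function}\label{sec:green}

We first fix notation. We write $\norm{\cdot}$ for the $L^2(\R)$ norm and $D=-i\partial$. Let $\varphi_0:\R\to[0,1]$ be smooth, supported in $[-1,4]$, and equal to $1$ on $[0,1]$. Let $\varphi_1(E)=\varphi_0(E)-\varphi_0(4E)$ for $E\ge0$ and $\varphi_1(E)=0$ for $E<0$, so that $\varphi_1$ is supported in $[\frac14,4]$. For dyadic $N\ge1$ we set
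\[
P_{\le N}=\varphi_0(D^2/N^2),\qquad P_1=P_{\le1},\qquad P_N=\varphi_1(D^2/N^2)\quad(N\ge2).
\]
We also use $P_{>N}=1-P_{\le N}$ and $\fatp_N=\sum_{N/4\le M\le4N}P_M$. Sums over capital letters are dyadic.

A \emph{weight} is a Lipschitz function $w:\R\to(0,1]$ with $|w'|\le2w$ and $w(x)\le2\jb{x-y}w(y)$. Examples are $w\equiv1$ and the translates of $w_N$. All estimates are uniform over weights. Young's inequality gives
\begin{equation}\label{eq:young}
\norm{w^i(F*f)}_{L^p}\lesssim\norm{\jb{x}^{|i|}F}_{L^1}\norm{w^if}_{L^p}\qquad(|i|\le2).
\end{equation}
For real $N\ge1$ we define
\begin{gather*}
\norm{f}_{N,w}:=\norm{w\,(N+\partial)^{-1}f},\qquad A_N(f):=\norm{(N+\partial)^{-1}f}_{L^2_{\ul}},\\
Z_N(f):=\sup_y\norm{f(\cdot+y)}_{N,w_N}.
\end{gather*}
Then $A_N\lesssim Z_N\lesssim NA_N$ and $A_1\sim\norm{\cdot}_{H^{-1}_{\ul}}$. By the resolvent identity, $A_N\lesssim A_K\lesssim_N A_N$ for $K\le N$. We also have $\norm{f}_{N,w}\lesssim N^{-1}\norm{wf}$ and, integrating by parts,
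\begin{equation}\label{eq:pair}
\Big|\int\phi fF\,dx\Big|\lesssim\norm{f}_{N,w}\big(N\norm{wF}+\norm{wF'}\big)\quad\text{if }|\phi|+|\phi'|\le w^2 .
\end{equation}

By Schur's test, $[w^{\pm1},P_M]w^{\mp1}$ has norm $O(M^{-1})$ on $L^2$. Hence the square function is bounded with weights $w^{\pm1}$. Duality and~\eqref{eq:young} then give, for $K\le N$,
\begin{equation}\label{eq:LP}
\begin{aligned}
\norm{wf}^2&\sim\norm{wP_{\le K}f}^2+\sum_{M>K}\norm{wP_Mf}^2,\\
\norm{f}_{N,w}^2&\sim N^{-2}\norm{wP_{\le K}f}^2+\sum_{M>K}(M+N)^{-2}\norm{wP_Mf}^2 .
\end{aligned}
\end{equation}
A multiplier that is $O(1)$ and has derivative $O(\jb{t}N^2)$ has norm $O(\jb t)$ on $L^2(w_N^{-2}dx)$, by Plancherel. By duality, it follows that
\begin{equation}\label{eq:speed}
\norm{w_Ne^{-t\partial^3}f}\lesssim\jb{t}\norm{w_Nf}\quad\text{if }\operatorname{supp}\hat f\subset[-8N,8N].
\end{equation}

The quantities that we will propagate are, for $0<R\le1$,
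\begin{gather*}
e_N(f;R):=N^{-2}\int_{|x|\le RN^2}|P_Nf|^2\,dx,\qquad \tau_M(f;R):=\sum_{N>M}e_N(f;R),\\
\cE_{K,R}(f):=\sup_y\Big\{K^{-2}\int_{|x-y|\le RK^2}|P_{\le K}f|^2\,dx+\tau_K(f(\cdot+y);R)\Big\}.
\end{gather*}
We abbreviate $\cE_R:=\cE_{1,R}$. Note that $\cE_{K,R}^{1/2}$ is a translation invariant norm.

\begin{lem}\label{lem:norms}
For $N\ge K$ we have $Z_N(f)^2\lesssim_R\cE_{K,R}(f)\lesssim_R\cE_R(f)\lesssim_{K,R}\cE_{K,R}(f)$.
\end{lem}

\begin{proof}
For all $M$ and $x$,
\[
(M+N)^{-2}w_N(x)^2\lesssim_R N^{-2}M^{-2}\int_{|x-y|\le RM^2}w_N(y)^2\,dy .
\]
Insert this into~\eqref{eq:LP}, with $M=K$ in the first term, and use $\int w_N^2\lesssim N^2$. This proves the first inequality. The first term in $\cE_{K,R}$ is $O(Z_K^2)$, and $e_M\lesssim_KZ_K^2$ for $M\le K$. So the other two inequalities follow from the first.
\end{proof}

We construct the diagonal Green's function through the Riccati equations
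\begin{equation}\label{eq:riccati}
p_\pm'\pm2\kappa p_\pm+p_\pm^2=u ,
\end{equation}
that is, by inverting the Miura--Gardner transform~\cite{Miu}. Here $u$ and $\kappa$ may be complex. For $\re\kappa>0$ we write
\[
b=\re\kappa,\qquad\gamma=\frac{b}{N+|\kappa|},\qquad \ell_\pm=(\partial\pm2\kappa)^{-1}u,\qquad v=(4\kappa^2-\partial^2)^{-1}u ,
\]
so that $\ell_\pm=\pm2\kappa v-v'$. The kernels of $(\partial\pm2\kappa)^{-1}$ are one-sided and bounded by $\rho(x):=e^{-2b|x|}$. The resolvent identity and~\eqref{eq:young} give $\norm{\ell_\pm}_{L^2_{\ul}}\lesssim\gamma^{-1}A_N(u)$ and
\begin{equation}\label{eq:linear}
\norm{w\ell_\pm}+N\norm{wv}+\norm{wv'}\lesssim\gamma^{-4}\norm{u}_{N,w}\quad\text{if }|\kappa|\le2N .
\end{equation}
For $N,A\ge1$ and a large absolute constant $C_0$, let
\[
\Omega(N,A):=\{\kappa\in\C:(\re\kappa)^3>C_0A^2(N+|\kappa|)^2\}.
\]
This set is open and connected, and it contains all large positive numbers. Below, exponents $\gamma^{-C}$ are absolute.

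\begin{lem}\label{lem:riccati}
If $A_N(u)\le A$ and $\kappa\in\Omega(N,A)$, then~\eqref{eq:riccati} has a unique solution $p_\pm=\ell_\pm+n_\pm$ with $\norm{n_\pm}_{L^\infty}\le b/4$. It is holomorphic in $(\kappa,u)$, and $h:=p_+-p_-$ obeys $\norm{h}_{L^\infty}\le|\kappa|$. If also $|\kappa|\le2N$ and $A_N(\tilde u)\le A$, then
\begin{gather}
\norm{wp_\pm}+N^{\frac12}\norm{wn_\pm}+N^{-\frac12}\norm{w(n_+-n_-)'}\lesssim_A\gamma^{-C}\norm{u}_{N,w},\label{eq:p}\\
\norm{w[p_\pm(u)-p_\pm(\tilde u)]}\lesssim\gamma^{-C}\norm{u-\tilde u}_{N,w}.\label{eq:lip}
\end{gather}
When $\kappa=N$ we have $\norm{wp_\pm}\sim\norm{u}_{N,w}$.
\end{lem}

\begin{proof}
The hypothesis on $\kappa$ reads $\gamma^{-2}A^2<b/C_0$. We must solve
\[
n_\pm=-(\partial\pm2\kappa)^{-1}(\ell_\pm+n_\pm)^2 .
\]
On the ball $\norm{n}_{L^\infty}\le b/4$, the right side is bounded by $C\gamma^{-2}A^2+\frac14\norm{n}_{L^\infty}$. Its Lipschitz constant is at most $Cb^{-1/2}\gamma^{-1}A+\frac14$. So the contraction principle gives a unique, holomorphic solution, and
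\[
\norm{n_\pm}_{L^\infty}+\norm{\rho*|p_\pm|^2}_{L^\infty}\lesssim\gamma^{-2}A^2 .
\]
Since $h=4\kappa v+n_+-n_-$ and $\norm{v}_{L^\infty}\lesssim b^{-1/2}\gamma^{-1}A$, we get $|h|\le|\kappa|$. When $|\kappa|\le2N$ we also get $|h|\lesssim_A\gamma^{-C}N^{1/2}$.

By Cauchy--Schwarz and~\eqref{eq:young}, for any $F$,
\begin{equation}\label{eq:small}
\norm{w\,(\rho*|p_\pm F|)}\le\norm{\rho*|p_\pm|^2}_{L^\infty}^{1/2}\norm{w^2(\rho*|F|^2)}_{L^1}^{1/2}\lesssim\gamma^{-1}Ab^{-\frac12}\norm{wF}.
\end{equation}
The last coefficient is at most $C_0^{-1/2}$. Take $F=p_\pm$ and absorb. (To ensure finiteness, first replace $w$ by $\min\{w,L\jb x^{-1}\}$, and then let $L\to\infty$.) We obtain $\norm{wp_\pm}\sim\norm{w\ell_\pm}$ and, since $b\ge\gamma N$, the bound on $n_\pm$. The choice $F=p_\pm(u)-p_\pm(\tilde u)$ gives~\eqref{eq:lip}. The remaining bound in~\eqref{eq:p} follows from
\[
(n_+-n_-)'=-2\kappa(n_++n_-)-h\,(p_++p_-).\qedhere
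\]
\end{proof}

The functions $m_\pm:=\pm\kappa+p_\pm$ solve $m'+m^2=u+\kappa^2$. They are the logarithmic derivatives of the solutions of $\psi''=(u+\kappa^2)\psi$ that decay at $\mp\infty$. Consequently,
\begin{equation}\label{eq:G}
G:=\frac1{g(\kappa,u)}=m_+-m_-=2\kappa+h,\qquad m_\pm=\pm\frac G2-\frac{G'}{2G}.
\end{equation}
In particular $G\in H^1_{\ul}$, $|G|\sim|\kappa|$, and $G$ determines $u$.

\begin{lem}\label{lem:auto}
Let $u$ be a real, weakly continuous distributional solution of~\eqref{eq:kdv} on $I$ that is bounded in $L^2_{\ul}$ on compact time intervals. Then $u$ is a solution in the sense of Definition~\ref{dfn:sol}.
\end{lem}

\begin{proof}
Continuity in $H^{-1}_{\loc}$ follows from Rellich's theorem, so only~\eqref{eq:green} needs proof. For any $m$ and $u=m'+m^2-\kappa^2$, a direct computation gives Miura's identity
\begin{equation}\label{eq:miura}
(\partial+2m)\big[(2u-4\kappa^2)m-u'\big]'=-u'''+6uu' .
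\end{equation}
Let $u^\epsilon$ be a spatial mollification of $u$. It solves KdV with forcing $f'$, where $f=3[(u^2)^\epsilon-(u^\epsilon)^2]$ is bounded in $L^\infty_tL^1_{\ul}$ and tends to $0$ in $L^1_{\loc}$.

For large real $\kappa$ we have $|p_\pm(u^\epsilon)|\le\kappa/2$ uniformly in $\epsilon$, because $\norm{\ell_\pm}_{L^\infty}\lesssim\kappa^{-1/2}\norm{u}_{L^2_{\ul}}$. The function $m=m_\pm(u^\epsilon)$ is smooth in $x$ and Lipschitz in $t$. By~\eqref{eq:miura}, the bounded function
\[
d:=\partial_tm-[(2u^\epsilon-4\kappa^2)m-(u^\epsilon)']'
\]
satisfies $(\partial+2m)d=f'$. Hence $d=f-(\partial+2m)^{-1}(2mf)$, and so
\[
|d|\le|f|+3\kappa\,e^{-\kappa|\cdot|}*|f|\to0\quad\text{in }L^1_{\loc}.
\]
Subtract the equations for $m_+$ and $m_-$, and let $\epsilon\to0$ using~\eqref{eq:lip}.
\end{proof}

We will use~\eqref{eq:green} through the following density and current:
\begin{equation}\label{eq:sigma}
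\begin{aligned}
\sigma&:=u-\tfrac1{4\kappa}(4\kappa^2-\partial^2)h=\tfrac12(p_+^2+p_-^2)-\tfrac1{4\kappa}(p_+^2-p_-^2)',\\
j&:=-4\kappa^2\sigma-\tfrac1{2\kappa}(4\kappa^2-\partial^2)(uh).
\end{aligned}
\end{equation}
The second formula for $\sigma$ follows from $(\partial\pm2\kappa)n_\pm=-p_\pm^2$. The density $\rho$ of~\cite{KV} is $2\kappa(4\kappa^2-\partial^2)^{-1}\sigma$.

\begin{lem}\label{lem:law}
Let $\kappa\in\Omega(N,A)$.
\begin{enumerate}[label=(\alph*)]
\item If $u$ is a solution with $A_N(u(t))\le A$ on $J$, then~\eqref{eq:green} holds on $J$ for this $\kappa$, and
\begin{equation}\label{eq:law}
\partial_t\sigma=(3u^2+j)' .
\end{equation}
\item If $A_N(u)\le A$, $|\kappa|\le2N$, and $|\phi^{(i)}|\le w^2$ for $0\le i\le3$, then
\[
\Big|\int\phi\,(\sigma-uv)\,dx\Big|+N^{-2}\Big|\int\phi\,(j+12\kappa^2uv)\,dx\Big|\lesssim_A\gamma^{-C}N^{-\frac12}\norm{u}_{N,w}^2 .
\]
\end{enumerate}
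\end{lem}

\begin{proof}
The identity~\eqref{eq:green} extends to $\Omega(N,A)$ by analytic continuation. It reads $\partial_th=(4\kappa u-4\kappa^2h+2uh)'$. Applying $\frac1{4\kappa}(4\kappa^2-\partial^2)$ gives $\partial_t(u-\sigma)=(-u''-j)'$. Subtracting this from KdV proves (a).

If $p_\pm$ is replaced by $\ell_\pm=\pm2\kappa v-v'$, then the second formula for $\sigma$ becomes
\[
4\kappa^2v^2+(v')^2+(v^2)''=uv+\tfrac32(v^2)'' .
\]
The error in this replacement is controlled by $\norm{w^2(p_\pm^2-\ell_\pm^2)}_{L^1}\le\norm{wn_\pm}\norm{w(p_\pm+\ell_\pm)}$. So~\eqref{eq:linear} and~\eqref{eq:p} give the first bound in (b). For the second we write
\[
j+12\kappa^2uv=-4\kappa^2(\sigma-uv)+2(uv)''-\tfrac1{2\kappa}(4\kappa^2-\partial^2)\big[u\,(n_+-n_-)\big].
\]
Move the derivatives onto $\phi$, and use~\eqref{eq:pair}, \eqref{eq:linear}, and~\eqref{eq:p}.
\end{proof}

\section{Transport in phase space}\label{sec:transport}

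In this section $N$ is a large dyadic number and $w$ is $w_1$ or $w_N$. Let $S(w)$ be the class of smooth symbols $a(x,E)$ that are supported in $-1\le E\le4$ and obey $|\partial_x^i\partial_E^la|\le C_{il}\,w(x)^2$ for all $i,l$. Implicit constants may depend on the $C_{il}$, which will never depend on $N$. We call $a$ \emph{annular} if it is supported in $\frac14\le E\le4$. Define
\[
\Op(a):=a(x,D^2/N^2),\qquad\mu_N(a,f):=N^{-2}\int f\,\Op(a)f\,dx ,
\]
where the multiplier acts first. The letter $k$ will denote an arbitrarily large exponent.

\begin{lem}\label{lem:symbol}
Let $a\in S(w)$.
\begin{enumerate}[label=(\alph*)]
\item We have $|\mu_N(a,f)|\lesssim\norm{f}_{N,w}^2$.
\item If $a=\phi(x)\varphi_1(E)^2$, then
\[
\mu_N(a,f)=N^{-2}\int\phi\,(P_Nf)^2\,dx+O(N^{-1}\norm{f}^2_{N,w}).
\]
The same holds with $\varphi_0$ and $P_{\le N}$.
\item If $a$ is annular, then $\mu_N(a,f)=\mu_N(a,\fatp_Nf)+O(N^{-k}\norm{f}^2_{N,w})$. If in addition $a$ is supported in $|x|\le L$, then
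\[
|\mu_N(a,f)|\lesssim N^{-2}\int_{|x|\le L+1}|\fatp_Nf|^2\,dx+N^{-k}\norm{f}_{N,w}^2 .
\]
\end{enumerate}
\end{lem}

\begin{proof}
The kernel of $\Op(a)$ has the form $\mathcal K(x,x-y)$, where
\begin{equation}\label{eq:kernel}
|\partial_x^i\partial_z^l\mathcal K(x,z)|\lesssim w(x)^2N^{1+l}\jb{Nz}^{-k}.
\end{equation}
Write $f=(N+\partial)(N+\partial)^{-1}f$ in both factors, integrate by parts, and use~\eqref{eq:young}. This proves (a), and its bilinear version, for any operator obeying~\eqref{eq:kernel}. The operator $N[\phi,P_N]P_N$ obeys~\eqref{eq:kernel}, which gives (b).

For (c), let $a^\flat=P_{\le N/8}a$, with the projection acting in $x$. Then $a-a^\flat\in N^{-k}S(w)$, and $\Op(a^\flat)=\fatp_N\Op(a^\flat)\fatp_N$. This proves the first claim. The second follows from~\eqref{eq:kernel} by separating the region $|x-y|\ge1$.
\end{proof}

The next proposition is the main estimate. It says that $\mu_N$ moves with the group velocity $-3\xi^2=-3EN^2$.

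\begin{prop}\label{prop:transport}
Let $J=[t_0,t_1]$ and let $a(t)$ be a smooth family of symbols. Assume that, uniformly on $J$,
\[
a,\ \partial_ta\in S(w_N),\qquad N^2\partial_xa=a_1+N^2a_2\quad\text{with }a_1\in S(w_N),\ a_2\in S(w_1).
\]
Let $u$ be either a solution of the Airy equation, or a solution of KdV with $\sup_JA_N(u)\le A$ and $N\ge N_0(A)$. Then
\[
\Err:=\mu_N(a,u)\Big|_{t_0}^{t_1}-\int_J\mu_N(\partial_ta-3EN^2\partial_xa,u)\,dt
\]
satisfies
\begin{equation}\label{eq:err}
|\Err|\lesssim N^{-\frac14}\Big(\sup_JZ_N(u)^2+\norm{u}_{Y(J)}^2\Big).
\end{equation}
If $a_2=0$, then the last term may be omitted. The constant depends on an upper bound for $|J|$ and, for KdV, on $A$.
\end{prop}

\begin{proof}
For the Airy equation we may assume that the right side is finite and, by mollification, that $u$ is smooth with bounded derivatives. Then
\[
\frac{d}{dt}\mu_N(a,u)=\mu_N(\partial_ta,u)+N^{-2}\int u\,[\partial^3,\Op(a)]u\,dx,
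\]
and
\[
[\partial^3,\Op(a)]=-3N^2\Op(E\partial_xa)+3\Op(\partial_x^2a)\partial+\Op(\partial_x^3a).
\]
By~\eqref{eq:kernel}, the last two terms contribute $O(N^{-1})\big(\norm{u}^2_{N,w_N}+N^2\norm{u}^2_{N,w_1}\big)$, where the second summand is absent if $a_2=0$. Since
\begin{equation}\label{eq:unit}
\int_JN^2\norm{u}_{N,w_1}^2\,dt\lesssim\int_J\norm{w_1u}^2\,dt\lesssim\norm{u}^2_{Y(J)},
\end{equation}
the claim follows.

We turn to KdV. Fix a small absolute constant $\epsilon>0$ and an integer $k_0\ge10/\epsilon$. For $a\in S(w)$ and $\zeta\in\C$ let
\[
\tilde a(x,\zeta)=\chi_0(2\im\zeta)\sum_{l\le k_0}\partial_E^la(x,\re\zeta)\frac{(i\im\zeta)^l}{l!},\qquad\nu_a=\tfrac1\pi\,\partial_{\bar\zeta}\tilde a .
\]
Then $|\partial_x^i\nu_a|\lesssim|\im\zeta|^{k_0}w^2$. If $H$ is holomorphic near the $\zeta$-support of $\tilde a$, then the Cauchy--Pompeiu formula gives
\begin{equation}\label{eq:HS}
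\int_\C\nu_aH(\zeta)\,d^2\zeta=0,\qquad\int_\C\nu_a\frac{H(\zeta)}{E-\zeta}\,d^2\zeta=a(x,E)H(E).
\end{equation}
We tie $\kappa$ to $\zeta$ by $-4\kappa^2=N^2\zeta$ and $\re\kappa>0$. On the support of $\nu_a$ we then have $|\kappa|\le2N$ and $\gamma\gtrsim|\im\zeta|$. Since $v(\zeta)=N^{-2}(D^2/N^2-\zeta)^{-1}u$, it follows from~\eqref{eq:HS} that
\begin{equation}\label{eq:quadratic}
\begin{aligned}
\mu_N(a,u)&=\iint\nu_a\,uv\,dx\,d^2\zeta,\\
\mu_N(3Ea,u)&=N^{-2}\iint\nu_a\,(-12\kappa^2uv)\,dx\,d^2\zeta .
\end{aligned}
\end{equation}

The nonlinear density is not available very near the real $\zeta$ axis. We therefore put $\zeta^*=\zeta$ if $|\im\zeta|\ge N^{-\epsilon}$, and $\zeta^*=i$ otherwise. The value of $\kappa$ corresponding to $\zeta^*$ has $\gamma\gtrsim N^{-\epsilon}$, and it lies in $\Omega(N,A)$ when $N\ge N_0(A)$. Define
\[
\cM(a,u):=\iint\nu_a\,\sigma(\zeta^*)\,dx\,d^2\zeta,\qquad\cJ(a,u):=N^{-2}\iint\nu_a\,j(\zeta^*)\,dx\,d^2\zeta ,
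\]
and the remainders
\[
\cR_0(a,u):=\cM(a,u)-\mu_N(a,u),\qquad\cR_1(a,u):=\cJ(a,u)-\mu_N(3Ea,u).
\]
These are linear in $a$ and holomorphic in $u$.

By~\eqref{eq:pair} and~\eqref{eq:linear}, replacing $\zeta$ by $\zeta^*$ in $v$ and $\kappa$ changes the integrals in~\eqref{eq:quadratic} by $O(N^{-\epsilon(k_0-4)}\norm{u}_{N,w}^2)$. By Lemma~\ref{lem:law}(b), the resulting integrals differ from $\cM$ and $\cJ$ by $O(N^{C\epsilon-1/2}\norm{u}^2_{N,w})$. Choosing $C\epsilon\le\frac14$ and $\epsilon<\frac13$, we obtain
\begin{equation}\label{eq:remainder}
|\cR_0(a,u)|+|\cR_1(a,u)|\lesssim_AN^{-\frac14}\norm{u}_{N,w}^2 .
\end{equation}

Now test~\eqref{eq:law} against $\nu_{a(t)}$ and integrate in $\zeta$. This is permitted because $w_N^2$ is integrable and $\sigma$ is continuous in time by~\eqref{eq:lip}. The term $3u^2$ does not depend on $\zeta$, so it drops out by the first identity in~\eqref{eq:HS}. We are left with
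\begin{equation}\label{eq:exact}
\Err=-\cR_0(a,u)\Big|_{t_0}^{t_1}+\int_J\big[\cR_0(\partial_ta,u)-\cR_1(a_1,u)-N^2\cR_1(a_2,u)\big]\,dt .
\end{equation}
Together with~\eqref{eq:remainder} and~\eqref{eq:unit}, this proves~\eqref{eq:err}.
\end{proof}

To propagate regularity, we need to know that low frequencies contribute almost nothing to the error. The following lemma is not needed for Theorem~\ref{thm:main}.

\begin{lem}\label{lem:refined}
In the KdV case of Proposition~\ref{prop:transport}, assume that $a$ is annular, $a_2=0$, and $\sup_JZ_N(u)\le A$. Fix $0<\delta\le\frac12$, and let $M$ be the largest dyadic number with $M\le N^{1-\delta}$. Then for every $k$ and all $N\ge N_0(A,\delta)$,
\[
|\Err|\lesssim N^{-\frac14}\sup_JZ_N(P_{>M}u)^2+N^{-k}.
\]
\end{lem}

\begin{proof}
By~\eqref{eq:exact}, it suffices to prove the corresponding bound for $\cR(f)=\cR_0(a,f)$ or $\cR_1(a,f)$, where $a\in S(w_N)$ is annular and $Z_N(f)\le A$. We may take $k_0$ as large as we like. By~\eqref{eq:remainder} we may replace $a$ by $P_{\le M}a$, at a cost $O(N^{-k})$.

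Let $f_0=P_{\le M}f$, $f_1=P_{>M}f$, and $\lambda=\min\{1,Z_N(f_1)\}$. By~\eqref{eq:remainder}, the holomorphic function $\cR(\alpha f_0+\beta f_1)=\sum c_{il}\alpha^i\beta^l$ is $O(N^{-1/4})$ for $|\alpha|\le2$ and $|\beta|\le2/\lambda$. Hence
\[
|c_{il}|\lesssim N^{-\frac14}2^{-i-l}\lambda^l .
\]
So the terms with $l\ge2$, or with $i>L:=\lceil(\log N)^2\rceil$, are acceptable.

For the other terms, note that the part of $p_\pm$ that is homogeneous of degree $d$ in the potential is given by
\begin{equation}\label{eq:recursion}
p_\pm^{[1]}=\ell_\pm,\qquad p_\pm^{[d]}=-(\partial\pm2\kappa)^{-1}\sum_{0<d'<d}p_\pm^{[d']}p_\pm^{[d-d']}.
\end{equation}
Let $M'\ge8LM$ be dyadic and minimal. Since frequencies add, $c_{i0}$ and $c_{i1}$ with $i\le L$ are unchanged when $f_1$ is replaced by $P_{\le M'}f_1$. By Cauchy's estimates on the unit polydisc, it now suffices to show that the homogeneous part $\cR^{[d]}(F)$ is $O(N^{-k-1})$ whenever $d\le L+1$, $Z_N(F)\lesssim A$, and $\hat F$ is supported in $[-2M',2M']$.

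Such an $F$ obeys $\Op(a)F=0$ and $\norm{F}_{L^\infty}\lesssim N^{3/2}$. All frequencies occurring in~\eqref{eq:recursion} are at most $2(L+1)M'\le N/5$. On functions with these frequencies, Bernstein's inequality and the Neumann series show that $(\partial\pm2\kappa)^{-1}$ is holomorphic in the whole region $|\kappa|>N/5$, with $L^\infty$ norm at most $|\kappa|^{-1}$. Thus $p^{[d]}_\pm$ extends holomorphically to this region, and $p_-^{[d]}(\kappa)=p_+^{[d]}(-\kappa)$. Since the Catalan numbers grow no faster than $4^d$,
\[
\norm{p_\pm^{[d]}}_{L^\infty}\le|\kappa|\big(4\norm{F}_{L^\infty}|\kappa|^{-2}\big)^d\le|\kappa| .
\]

By~\eqref{eq:sigma}, $H=\sigma^{[d]}$ and $H=j^{[d]}$ are even in $\kappa$. Hence they are holomorphic functions of $\zeta$ for $|\zeta|>\frac4{25}$. This region contains $\zeta=i$ and the support of $\tilde a$, and there they are $O(N^C)$. By~\eqref{eq:HS},
\[
\iint\nu_aH(\zeta^*)\,dx\,d^2\zeta=\iint\nu_a\,[H(\zeta^*)-H(\zeta)]\,dx\,d^2\zeta=O(N^{C+2-\epsilon k_0}).
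\]
This is $O(N^{-k-1})$ for $k_0$ large.
\end{proof}

\section{A priori estimates and equicontinuity}\label{sec:apriori}

We apply Proposition~\ref{prop:transport} to three choices of symbol. Constants in this section may depend on $R$ and $J$. Every estimate also applies to all spatial translates of $u$, with the same constants. The first choice compares KdV with Airy.

\begin{lem}\label{lem:compare}
Let $u$ be a solution with $u(0)=u_0$ and $\sup_JZ_N(u)\le A$, where $0\in J$ and $N\ge N_0(A)$. Let $\chi$ be smooth with $|\chi^{(i)}|\lesssim_i\jb x^{-2}$. Then for $t\in J$,
\begin{gather}
N^{-2}\Big|\int\chi(x/N^2)\big(|P_Nu(t)|^2-|P_Nu_{\lin}(t)|^2\big)\,dx\Big|\lesssim_AN^{-\frac14},\label{eq:compare}\\
N^{-2}\Big|\int\chi(x/N^2)|P_{\le N}u(t)|^2\,dx\Big|\le CZ_N(u_0)^2+C_AN^{-\frac14},\label{eq:low}
\end{gather}
where $C$ does not depend on $A$. In the notation of Lemma~\ref{lem:refined}, the right side of~\eqref{eq:compare} may be replaced by $N^{-1/4}\sup_JZ_N(P_{>M}u)^2+N^{-k}$.
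\end{lem}

\begin{proof}
The symbols
\[
a(s)=\chi\big(N^{-2}x+3E(s-t)\big)\varphi_i(E)^2,\qquad i=0,1,
\]
solve $\partial_sa=3EN^2\partial_xa$, and they satisfy the hypotheses of Proposition~\ref{prop:transport} with $a_2=0$. For $i=0$, that proposition and Lemma~\ref{lem:symbol}(a,b) give~\eqref{eq:low}.

For $i=1$, let $U(s)=e^{-s\partial^3}\fatp_Nu_0$. By~\eqref{eq:speed}, $Z_N(U(s))\lesssim Z_N(\fatp_Nu_0)$. We use Lemma~\ref{lem:symbol}(c) and Proposition~\ref{prop:transport} alternately:
\begin{align*}
\mu_N(a(t),\fatp_Nu(t))&\approx\mu_N(a(t),u(t))\approx\mu_N(a(0),u_0)\\
&\approx\mu_N(a(0),U(0))\approx\mu_N(a(t),U(t)).
\end{align*}
Then we apply Lemma~\ref{lem:symbol}(b) at both ends. Apart from $\Err$ for the KdV solution, all errors are $O(N^{-1/4}\sup_JZ_N(\fatp_Nu)^2+N^{-k})$. Since $Z_N(\fatp_Nu)\lesssim Z_N(P_{>M}u)\lesssim A$ for $M\le N/16$, both forms of~\eqref{eq:compare} follow, the second by Lemma~\ref{lem:refined}.
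\end{proof}

Next we relate the mass at a fixed time to the flux past the origin. Define
\[
\Theta_M(u;J):=\sum_{N>M}\int_J\norm{w_1P_Nu(t)}^2\,dt ,
\]
and note that $\Theta_M(u;J)\lesssim\norm{u}_{Y(J)}^2$ by~\eqref{eq:LP}. In the next two lemmas, $u$ is either a solution of KdV with $\sup_JA_1(u)\le A$, or a solution of the Airy equation. In the first case the constants, including $M_0$, depend on $A$.

\begin{lem}\label{lem:trace}
Let $J=[t-4R,t+4R]$ and $\norm{u}_{Y(J)}<\infty$. Then for $M\ge M_0$,
\begin{gather}
\tau_M(u(t);R)\lesssim\Theta_{M/4}(u;J)+M^{-\frac14}\norm{u}_{Y(J)}^2,\label{eq:trace}\\
\cE_R(u(t))\lesssim\norm{u}_{Y(J)}^2+A_1(u(t))^2.\label{eq:trace2}
\end{gather}
For the Airy equation, the last term in~\eqref{eq:trace2} may be omitted.
\end{lem}

\begin{proof}
We first show that
\begin{equation}\label{eq:ZY}
\sup_JZ_N(u)\lesssim\norm{u}_{Y(J)},
\end{equation}
for all large $N$ in the KdV case and for all $N\ge1$ in the Airy case. For KdV, take $\kappa=N$ and $\mathcal N=\int w_N^2\sigma\,dx$. By~\eqref{eq:sigma} and Lemma~\ref{lem:riccati}, $\mathcal N\sim\norm{u}^2_{N,w_N}$. By Lemma~\ref{lem:law}, \eqref{eq:pair}, and~\eqref{eq:linear},
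\[
|\mathcal N|+|\partial_t\mathcal N|\lesssim N^{-2}\norm{w_Nu}^2 .
\]
For Airy, mollify $u$ and take $\mathcal N=\int w_N^2f^2\,dx$ with $f=(N+\partial)^{-1}u$. Then
\[
\partial_t\mathcal N=\int\big[(w_N^2)'''f^2-3(w_N^2)'(f')^2\big]\,dx,
\]
so the same bound holds. In both cases the time integral of this bound is $O(\norm{u}_{Y(J)}^2)$, which proves~\eqref{eq:ZY}.

Now let $\theta$ be smooth, with $\theta=0$ for $x\le-1$ and $\theta=1$ for $x\ge1$, and let
\[
c(s)=\chi_0\big(R^{-1}[N^{-2}x+3E(s-t)]\big)\varphi_1(E)^2 .
\]
If $RN^2\ge1$, then $\theta c$ vanishes at $s=t+4R$ and $(1-\theta)c$ vanishes at $s=t-4R$. Apply Proposition~\ref{prop:transport} to $\theta c$ on $[t,t+4R]$ and to $(1-\theta)c$ on $[t-4R,t]$, and add the results. Using~\eqref{eq:ZY}, we get
\[
\mu_N(c(t),u(t))=3N^2\int_J\mu_N(E\theta'c,u)\,ds+O\big(N^{-\frac14}\norm{u}_{Y(J)}^2\big).
\]
The symbol $E\theta'c$ is annular and belongs to $S(w_1)$. So Lemma~\ref{lem:symbol} and~\eqref{eq:unit} yield
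\[
e_N(u(t);R)\lesssim\int_J\norm{w_1\fatp_Nu}^2\,ds+N^{-\frac14}\norm{u}_{Y(J)}^2 .
\]
Summing over $N>M$ gives~\eqref{eq:trace}. The frequencies $N\le M_0$ are controlled by $A_1(u(t))$, which gives~\eqref{eq:trace2}. For Airy, $A_1(u(t))\lesssim\norm{u}_{Y(J)}$ by~\eqref{eq:ZY}.
\end{proof}

The converse is a local smoothing estimate.

\begin{lem}\label{lem:smoothing}
If $\cE:=\sup_J\cE_R(u)<\infty$, then $\norm{u}_{Y(J)}^2\lesssim\cE$, and for $M\ge M_0$,
\begin{equation}\label{eq:smoothing}
\Theta_M(u;J)\lesssim\sup_J\tau_{M/4}(u;R)+M^{-\frac14}\cE .
\end{equation}
\end{lem}

\begin{proof}
Assume first that $\norm{u}_{Y(J)}<\infty$; for KdV this is part of Definition~\ref{dfn:sol}. Let $\chi(x)=\chi_0(100x/(RN^2))$ and
\[
a=\arctan(x)\,\chi(x)\,\frac{\varphi_1(E)^2}{3E}.
\]
Then $3EN^2\partial_xa=N^2w_1^2\chi\varphi_1^2+a_3$. Both $a$ and $a_3$ are annular symbols in $S(w_N)$ supported in $|x|\le RN^2/50$. We apply Proposition~\ref{prop:transport}. We estimate the terms containing $a$ and $a_3$ by Lemma~\ref{lem:symbol}(c), and the main term by Lemma~\ref{lem:symbol}(b) and~\eqref{eq:unit}. Since $Z_N^2\lesssim\cE$ and $w_1^2(1-\chi)\lesssim N^{-4}w_N^2$, we obtain
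\[
\int_J\norm{w_1P_Nu}^2\,dt\lesssim\sup_J\sum_{N/4\le N'\le4N}e_{N'}(u;R)+N^{-\frac14}\big(\cE+\norm{u}_{Y(J)}^2\big),
\]
where more precisely the supremum stands for the sum of the values at the two endpoints of $J$ and the integral over $J$. In this more precise form the estimate may be summed over $N>M$, which gives
\[
\Theta_M(u;J)\lesssim\sup_J\tau_{M/4}(u;R)+M^{-\frac14}\big(\cE+\norm{u}_{Y(J)}^2\big).
\]
Applying this to all translates and using~\eqref{eq:LP}, we find
\[
\norm{u}_{Y(J)}^2\lesssim M^2\cE+M^{-\frac14}\norm{u}_{Y(J)}^2 .
\]
Taking $M$ large proves both claims.

For a general Airy solution, apply this argument to $P_{\le L}u$. That function is bounded, and $\cE_R(P_{\le L}u)\lesssim\cE_R(u)$ by Minkowski's inequality. Letting $L\to\infty$ shows that $\norm{u}_{Y(J)}$ is finite.
\end{proof}

We can now close the estimates. By~\cite{BS}, real Schwartz data give global solutions of KdV that belong to $C^1_tH^k$ for every $k$. By Lemma~\ref{lem:auto}, these are solutions in our sense.

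\begin{prop}\label{prop:apriori}
Let $0<R\le\frac12$, $0\in J$, and $J'=J+[-8R,8R]$. Suppose that $\norm{u_{\lin}}_{Y(J')}\le B$.
\begin{enumerate}[label=(\alph*)]
\item If $u_0$ is Schwartz, then the solution obeys
\begin{equation}\label{eq:apriori}
\sup_J\cE_R(u)+\norm{u}_{Y(J)}^2\le C(B,J,R).
\end{equation}
\item Any solution with data $u_0$ that obeys~\eqref{eq:apriori} also obeys, for $M\ge M_0(B,J,R)$,
\begin{equation}\label{eq:equi}
\sup_J\tau_M(u;R)+\Theta_M(u;J)\lesssim_B\Theta_{M/16}(u_{\lin};J')+M^{-\frac14}.
\end{equation}
\end{enumerate}
\end{prop}

\begin{proof}
By Lemma~\ref{lem:trace}, $\sup_J\cE_{2R}(u_{\lin})\lesssim B^2$. By Lemma~\ref{lem:norms}, $Z_K(u_0)^2+\cE_{K,R}(u_0)\le C_1B^2$ uniformly in $K$.

Suppose that $\cE_{K,R}(u)\le A^2$ on a subinterval of $J$ containing $0$. There we have $Z_N(u)\lesssim A$ for all $N\ge K$. If $K\ge K_0(A)$, then Lemma~\ref{lem:compare} with $\chi=\chi_0(\cdot/R)$ gives
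\begin{equation}\label{eq:block}
e_N(u(t);R)\le e_N(u_{\lin}(t);2R)+C_AN^{-\frac14}\qquad(N>K).
\end{equation}
We add these bounds to~\eqref{eq:low} at $N=K$, and take the supremum over translates. After enlarging $C_1$, we obtain
\[
\cE_{K,R}(u(t))\le C_1B^2+C_AK^{-\frac14},
\]
with $C_1$ independent of $A$ and $K$. Choose $A^2=C_1B^2+2$, and then choose $K\ge K_0(A)$ so that $C_AK^{-1/4}\le1$. The function $\cE_{K,R}(u(t))$ is continuous in $t$, because $\cE_{K,R}\lesssim\norm{\cdot}_{L^2}^2$. Hence $\cE_{K,R}(u)\le A^2$ on all of $J$. Lemmas~\ref{lem:norms} and~\ref{lem:smoothing} now give (a).

For (b), the bound~\eqref{eq:apriori} controls every $Z_N(u)$, so~\eqref{eq:block} holds for all large $N$. Sum it over $N>M$, apply~\eqref{eq:trace} to $u_{\lin}$, and then apply~\eqref{eq:smoothing} to $u$.
\end{proof}

\section{Uniqueness}\label{sec:unique}

\begin{prop}\label{prop:unique}
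If $u_1$ and $u_2$ are solutions on $I\ni0$ with $u_1(0)=u_2(0)$, then $u_1=u_2$.
\end{prop}

\begin{proof}
Fix a compact interval $J\subset I$ containing $0$, and $A\ge1$ with $A_1(u_i(t))\le A$ on $J$ for $i=1,2$. Let $\kappa\in\Omega(1,A)$, and let $G_i$ be the function~\eqref{eq:G} for $u_i$. Fix $\phi\in C_c^\infty$ with $\int\phi=1$, and define
\[
S_i(t,x):=\frac12\int\phi(y)\int_y^xG_i(t,y')\,dy'\,dy+\int_0^t\!\!\int\phi\,(u_i-2\kappa^2)G_i\,dy\,ds .
\]
This function is holomorphic in $\kappa$, and $S_1=S_2$ at $t=0$. By~\eqref{eq:green},
\[
S_i'=\tfrac12G_i,\qquad\partial_tS_i=(u_i-2\kappa^2)G_i .
\]
We will show that $S_1=S_2$.

For large real $\kappa$, set $z=\kappa^2$ and $\psi_{i,\pm}=G_i^{-1/2}e^{\pm S_i}$. By~\eqref{eq:G}, $\psi_{i,\pm}'=m_{i,\pm}\psi_{i,\pm}$. So $\psi_{i,-}\psi_{i,+}'-\psi_{i,-}'\psi_{i,+}=1$, and both functions solve the Lax pair
\begin{equation}\label{eq:lax}
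\psi''=(u_i+z)\psi,\qquad\partial_t\psi=-(u_i\psi)'+(3u_i-4z)\psi' .
\end{equation}
The second equation follows from~\eqref{eq:green} and the chain rule. The chain rule is justified by mollifying in $x$. Indeed, $G_i$ is bounded above and below, $G_i$ and $S_i$ belong to $C_tH^1_{\loc}$, and their time derivatives belong to $L^2_tH^{-1}_{\loc}$.

Fix $t\in J$ and $x\in\R$, and consider
\begin{equation}\label{eq:Delta}
\Delta(z):=\big[\psi_{1,+}\psi_{2,-}-\psi_{1,-}\psi_{2,+}\big](t,x)=\frac{2\sinh(S_1-S_2)}{\sqrt{G_1G_2}}(t,x).
\end{equation}

\emph{Step 1: $\Delta$ extends to an entire function of order at most $2$.} For this step we translate so that $x=0$. Fix real $\phi_1,\phi_2\in C_c^\infty(-1,1)$ dual to the functions $1$ and $y$, and call $(\int\phi_1\Psi,\int\phi_2\Psi)$ the moments of $\Psi$. The map sending $\Psi$ to $\Psi''$ and its moments is an isomorphism from $H^1(-1,1)$ to $H^{-1}(-1,1)\times\C^2$.

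Let $r$ be large and $|z|<r$. For $\Psi(y)=\psi(y/r)$, the first equation of~\eqref{eq:lax} at time $s$ becomes
\[
\Psi''=r^{-2}\big[u_i(s,y/r)+z\big]\Psi\quad\text{on }(-1,1).
\]
This potential is the derivative of a function whose $L^2(-1,1)$ norm is $O(Ar^{-1/2})$. So multiplication by it has small norm from $H^1$ to $H^{-1}$. By a Neumann series, for each $c\in\C^2$ there is a unique solution $\cP_i(s,z)c$ with moments $c$. It is continuous in $s$, holomorphic in $|z|<r$, and equal to $c_1+c_2y+O(Ar^{-1/2}|c|)$ in $H^1$.

Test the second equation of~\eqref{eq:lax} against $r\phi_l(rx)$, and substitute $\Psi=\cP_i(s,z)c(s)$. We find that the moments $c(s)$ of the rescaled $\psi_{i,\pm}(s)$ solve a linear system $\dot c=\mathcal A_i(s,z)c$. The matrix $\mathcal A_i$ is defined and holomorphic for all $|z|<r$, and
\[
|\mathcal A_i(s,z)|\lesssim r^2\big(1+\norm{u_i(s)}_{L^2(-1,1)}\big).
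\]
This bound is integrable in $s$. So the propagator from time $0$ to time $t$ is holomorphic and bounded by $e^{Cr^2}$. Composing it with $\cP_i(t,z)$ and evaluating at $y=0$, we obtain row vectors $\Lambda_i(z)$, holomorphic and $O(e^{Cr^2})$ on $|z|<r$, such that
\[
\psi_{i,\pm}(t,0)=\Lambda_i(z)c_\pm\quad\text{for large real }z<r .
\]
Here $c_\pm$ are the moments at time $0$, which do not depend on $i$. Therefore $\Delta$ is, up to a fixed sign, the product $\det(\Lambda_1,\Lambda_2)\det(c_-,c_+)$.

Let $\omega(z)$ be the average over $(-1,1)$ of the Wronskian of $\cP_1(0,z)(1,0)$ and $\cP_1(0,z)(0,1)$. It is holomorphic, and $|\omega-1|\le\frac12$. Since $\psi_{1,-}$ and $\psi_{1,+}$ have Wronskian $1$, we have $\det(c_-,c_+)=1/(r\omega(z))$. Thus $\Delta$ extends holomorphically to $|z|<r$, with $|\Delta|\lesssim e^{Cr^2}$. These extensions agree on a real interval, so they define an entire function of order at most $2$.

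\emph{Step 2: $\Delta$ decays along rays.} By analytic continuation,
\[
\Delta(\kappa^2)^2=\frac{4\sinh^2(S_1-S_2)}{G_1G_2}\quad\text{for all }\kappa\in\Omega(1,A).
\]
Let $\kappa\to\infty$ along a ray in the open right half-plane. We apply Lemma~\ref{lem:riccati} with $N=|\kappa|$, so that $\gamma$ is constant. For either solution,
\[
\norm{w_1p_\pm(s)}\lesssim\min\big\{1,\ |\kappa|^{-1}\norm{w_1u(s)}\big\}.
\]
By~\eqref{eq:sigma},
\[
(u-2\kappa^2)G=-4\kappa^3+2\kappa\sigma-\tfrac12h''+uh .
\]
Tested against $\phi$, the last three terms are $O(1+\norm{w_1u(s)})$, which is integrable in time. Also, $G_1-G_2=h_1-h_2$ is bounded in $L^2_{\loc}$. Hence $(S_1-S_2)(t,x)=O(1)$, and so $\Delta(\kappa^2)=O(|\kappa|^{-1})$.

In particular, $\Delta$ tends to zero along the five rays $\arg z=2\pi l/5$, $|l|\le2$. These divide the plane into sectors of opening less than $\pi/2$. By the Phragm\'en--Lindel\"of principle and Liouville's theorem, $\Delta\equiv0$. For large real $\kappa$, \eqref{eq:Delta} now gives $S_1(t,x)=S_2(t,x)$. As $(t,x)$ was arbitrary, $G_1=G_2$, and hence $u_1=u_2$.
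\end{proof}

\section{Well-posedness}\label{sec:wp}

We call a set $Q$ of real initial data \emph{equicontinuous on $I$} if, for every compact $J\subset I$,
\[
\sup_{u_0\in Q}\norm{u_{\lin}}_{Y(J)}<\infty\qquad\text{and}\qquad\lim_{M\to\infty}\,\sup_{u_0\in Q}\Theta_M(u_{\lin};J)=0 .
\]
A sequence as in Theorem~\ref{thm:main}(iii) is equicontinuous. Indeed, its Airy evolutions converge in $L^2(J\times\R;w_1^2\,dx\,dt)$, and we may apply~\eqref{eq:LP}. Such a sequence also converges to $u_0$ as distributions, as one sees by pairing with $e^{-t\partial^3}\phi$ and averaging in $t$.

\begin{prop}\label{prop:conv}
Every real $u_0$ obeying~\eqref{eq:airy} is a limit of Schwartz data in the sense of Theorem~\ref{thm:main}(iii), and it has a solution on $I$. This solution obeys~\eqref{eq:apriori} and~\eqref{eq:equi} whenever $J'\subset I$. If the data $u_{0,n}$ are equicontinuous on $I$ and converge to $u_0$ as distributions, then $u_n\to u$ in $L^2_{\loc}(I\times\R)$ and in each $C(J;H^{-1}_{\loc})$.
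\end{prop}

\begin{proof}
We first prove the last claim, assuming that the solutions $u_n$ exist and obey~\eqref{eq:apriori} uniformly. Fix $J\ni0$, and fix $R$ with $J'\subset I$. By~\eqref{eq:equi}, the quantities $\sup_J\tau_M(u_n;R)$ and $\Theta_M(u_n;J)$ tend to $0$ as $M\to\infty$, uniformly in $n$. Since $w_1\lesssim_RN^{-2}w_N$ for $|x|\ge RN^2$,
\[
N^{-2}\norm{w_1P_Nf}^2\lesssim e_N(f;R)+N^{-4}Z_N(f)^2 .
\]
It follows that $P_{>M}u_n\to0$ as $M\to\infty$, uniformly in $n$, in both of the norms
\begin{equation}\label{eq:two}
\sup_J\norm{\cdot}_{1,w_1}\qquad\text{and}\qquad\Big(\int_J\norm{w_1\,\cdot\,}^2\,dt\Big)^{\frac12}.
\end{equation}

For fixed $M$, the functions $P_{\le M}u_n$ and their spatial derivatives are uniformly bounded. They are also locally equicontinuous in time. This follows from~\eqref{eq:kdv} and the bound
\[
\int_s^t\norm{w_1u_n}^2\,dt'\lesssim L^2|t-s|+\Theta_L(u_n;J),\qquad L\ge1 .
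\]
By the Arzel\`a--Ascoli theorem and a diagonal argument, every subsequence has a further subsequence that converges in the norms~\eqref{eq:two} for every $J$.

The limit has data $u_0$, solves~\eqref{eq:kdv}, and obeys~\eqref{eq:apriori} by Fatou's lemma. On each $J$, Lemma~\ref{lem:law}(a) gives~\eqref{eq:green} for $u_n$ in a range of $\kappa$ independent of $n$. By~\eqref{eq:lip}, this identity passes to the limit. So the limit is a solution. By Proposition~\ref{prop:unique}, the whole sequence converges.

Now let $u_0$ obey~\eqref{eq:airy}. By Lemma~\ref{lem:trace}, $u_0\in H^{-1}_{\ul}$, so $f_n=P_{\le2^n}u_0$ is bounded. Let $\chi$ be a real Schwartz function with $\chi(0)=1$ and $\hat\chi\in C_c^\infty$. Put $u_{0,n}=\chi(\cdot/L_n)f_n$, which is Schwartz. On functions with bounded frequency support, $e^{-t\partial^3}$ acts by convolution with a Schwartz kernel. So we can choose $L_n\ge n$ with
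\[
\norm{e^{-t\partial^3}u_{0,n}-\chi(\cdot/L_n)e^{-t\partial^3}f_n}_{L^\infty}\le\tfrac1n\qquad\text{for }|t|\le n .
\]
Then $e^{-t\partial^3}u_{0,n}\to u_{\lin}$ in $L^2_{\loc}$, and
\[
\limsup_n\norm{e^{-t\partial^3}u_{0,n}}_{Y(J')}\lesssim\norm{u_{\lin}}_{Y(J')}.
\]
By Proposition~\ref{prop:apriori}(a), the first part of the proof applies to this sequence. It yields a solution obeying~\eqref{eq:apriori}, after a change of the constant $C(B,J,R)$, and hence also~\eqref{eq:equi}. This in turn removes the assumption made at the start.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Propositions~\ref{prop:unique} and~\ref{prop:conv}, it only remains to show that~\eqref{eq:airy} is necessary. Let $u$ be a solution on $I$. Let $J\ni0$ be compact, and choose $0<R\le\frac12$ with $J+[-8R,8R]\subset I$. By Lemma~\ref{lem:trace}, $\sup_J\cE_{2R}(u)<\infty$. So $Z_N(u)$ is bounded uniformly in $N$ and $t\in J$. For large $N$, \eqref{eq:compare} gives
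\[
e_N(u_{\lin}(t);R)\le e_N(u(t);2R)+CN^{-\frac14}.
\]
The remaining values of $N$ are controlled by~\eqref{eq:speed}. These bounds hold for all translates, so $\sup_J\cE_R(u_{\lin})<\infty$. Lemma~\ref{lem:smoothing} then shows that $\norm{u_{\lin}}_{Y(J)}<\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:X}]
Let $Q\subset X$ be a bounded set on which the series in~\eqref{eq:X} converges uniformly in both $y$ and $f$. Compact subsets of $X$ and bounded subsets of $H^s_{\ul}$, $s>0$, have this property. By~\eqref{eq:speed},
\[
e_N(e^{-t\partial^3}f;1)\lesssim\jb t^2N^{-2}\norm{w_NP_Nf}^2 .
\]
So, by Lemma~\ref{lem:smoothing}, the set of all translates of elements of $Q$ is equicontinuous on $\R$. The corresponding solutions are therefore global, and they obey~\eqref{eq:apriori} uniformly. Using~\eqref{eq:compare} with $\chi=\jb x^{-2}$, together with~\eqref{eq:speed}, we get
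\begin{equation}\label{eq:Xblock}
N^{-2}\norm{w_N(\cdot-y)P_Nu(t)}^2\lesssim N^{-2}\norm{w_N(\cdot-y)P_Nu_0}^2+N^{-\frac14}
\end{equation}
for $|t|\le T$. Hence $u(t)\in X$, and the series for $u(t)$ converges uniformly in $y$, $|t|\le T$, and $u_0\in Q$.

Let $(t_n,u_{0,n})\to(t,u_0)$ in $\R\times X$. Because the tails are uniformly small, it suffices to show that $u_n(t_n)\to u(t)$ in $H^{-1}_{\ul}$. Take any sequence $y_n\in\R$. Along a subsequence, $u_0(\cdot+y_n)$ converges as distributions, and $u_{0,n}(\cdot+y_n)$ has the same limit. By Proposition~\ref{prop:conv}, both sequences of translated solutions converge to the same solution in $C([-T,T];H^{-1}_{\loc})$. Hence $[u_n(t_n)-u(t)](\cdot+y_n)\to0$ in $H^{-1}_{\loc}$ along this subsequence. Since $y_n$ was arbitrary, continuity follows.

Now let $u_0$ range over a bounded subset of $H^s_{\ul}$. Let $\beta_N$ be the supremum of the left side of~\eqref{eq:Xblock} over $y$, $|t|\le T$, and $u_0$. Then $\beta_N\lesssim N^{-2s}+N^{-1/4}$. Suppose that $\beta_N\lesssim N^{-\alpha}$ with $0<\alpha\le2s$. By Lemma~\ref{lem:norms},
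\[
Z_N(P_{>M}u)\lesssim\sum_{N'>M}\beta_{N'}^{1/2}\lesssim M^{-\alpha/2}.
\]
The last statement of Lemma~\ref{lem:compare}, with $\delta=\min\{\frac12,\frac1{16s}\}$, then gives
\[
\beta_N\lesssim N^{-2s}+N^{-\frac14-\alpha(1-\delta)}\lesssim N^{-2s}+N^{-\alpha-\frac18}.
\]
After finitely many steps we reach $\beta_N\lesssim N^{-2s}$, whence $\norm{P_Nu(t)}_{L^2_{\ul}}\lesssim N^{1-s}$. This gives the bound in $H^r_{\ul}$ for $r<s-1$. Continuity follows by interpolation with continuity in $H^{-1}_{\ul}$.
\end{proof}

In the next proof we follow~\cite{Lexotic} in treating the background as a forcing term in an $H^{-1}$ conservation law for the perturbation.

\begin{proof}[Proof of Theorem~\ref{thm:tide}]
Fix $J=[-T,T]$ and a compact set $Q\subset H^{-1}(\R)$. For $q_0\in Q$ and dyadic $n$, apply $\chi_0(\cdot/n)P_{\le n}$ to both $V_0$ and $q_0$. The resulting backgrounds are Schwartz and bounded in $H^s_{\ul}$. The resulting perturbations are Schwartz and form a precompact subset of $H^{-1}$. We prove estimates that are uniform over these smooth data, and we keep the names $V$ and $V+q$ for their solutions.

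By Theorem~\ref{thm:X}, $V$ is bounded in $W^{1,\infty}$ and $q$ is bounded in $H^{-1}_{\ul}$. Applying~\eqref{eq:equi} to all translates of $V$ and $V+q$ gives
\begin{equation}\label{eq:qtail}
\norm{P_{>M}q}_{Y(J)}\to0\quad\text{uniformly as }M\to\infty .
\end{equation}

Fix a large $\kappa=N$, on which constants may now depend, and let $p=p_+(q)$. Then $\norm{wp}\sim\norm{q}_{\kappa,w}$ for every weight, and $p$ is smooth with all derivatives in $L^2$. Since $\partial_tq=-q'''+6qq'+6(Vq)'$, the identity~\eqref{eq:miura} gives
\begin{gather*}
\partial_tp=-p'''+6(p^2+2\kappa p)p'+6Vp'+F,\\
\text{where}\quad(\partial+2\kappa+2p)F=6V'(2\kappa p+p^2).
\end{gather*}
By~\eqref{eq:small}, $\norm{wF}\lesssim\norm{wp}$. Moreover,
\begin{equation}\label{eq:gardner}
\partial_t(p^2)=\big[-(p^2)''+3(p')^2+3p^4+8\kappa p^3\big]'+6V(p^2)'+2pF .
\end{equation}
Integrating in $x$ and using Gr\"onwall's inequality, we get $\sup_J\norm{q}_{H^{-1}}\lesssim\norm{q(0)}_{H^{-1}}$.

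To control $q$ near spatial infinity, we use the weight $w=\jb x(L^2+x^2)^{-1/2}$ with $L\ge1$. It obeys
\[
|(w^2)'''|\lesssim w^2,\qquad|(w^2)'|\le L^{-1}\jb{x/L}^{-2}.
\]
From $q^2=(p')^2+(2\kappa p+p^2)^2+(2\kappa p^2+\frac23p^3)'$ and an integration by parts,
\[
\int\jb{x/L}^{-2}\big[(p')^2+p^4+|p|^3\big]\,dx\lesssim\int\jb{x/L}^{-2}(q^2+p^2)\,dx .
\]
Multiply~\eqref{eq:gardner} by $w^2$, integrate, and apply Gr\"onwall's inequality again. For every $M$ we obtain
\begin{align*}
\sup_J\norm{q}_{\kappa,w}^2&\lesssim\norm{q(0)}_{\kappa,w}^2+L^{-1}\int_J\!\int\jb{x/L}^{-2}(q^2+p^2)\,dx\,dt\\
&\lesssim\norm{q(0)}_{\kappa,w}^2+L^{-1}M^2+\norm{P_{>M}q}_{Y(J)}^2 .
\end{align*}
By precompactness of the data and~\eqref{eq:qtail}, the left side tends to $0$ uniformly as $L\to\infty$.

By Proposition~\ref{prop:conv} and Fatou's lemma, both conclusions pass to the solutions with data $V_0$ and $V_0+q_0$, $q_0\in Q$. Thus $(\kappa+\partial)^{-1}q(t)$ is bounded and tight in $L^2$, uniformly for $t\in J$ and $q_0\in Q$. By Theorem~\ref{thm:X}, it depends continuously on $(t,q_0)$ in $L^2_{\loc}$. Hence it does so in $L^2$.
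\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:none}]
If $u_0$ has a solution near $t=0$, then Lemma~\ref{lem:trace} shows that $\sum_Ne_N(u_0;R)<\infty$ for some $R\in\{1,\frac12,\frac13,\dots\}$. Fix such an $R$. The seminorms $(\sum_{N\le M}e_N(\cdot\,;R))^{1/2}$ are continuous on each of the spaces in question. By the Banach--Steinhaus theorem, it suffices to show that they are not uniformly bounded on the unit ball.

Let $\chi\not\equiv0$ be a real Schwartz function with $\chi(0)=0$ and $\operatorname{supp}\hat\chi\subset[-1,1]$. Put $N_l=16^l$ and
\[
F_n(x)=\sum_{l=1}^n\chi(x/N_l^2)\cos(N_lx).
\]
Since $\varphi_1(1)=1$, the function $P_{N_l}F_n$ equals the $l$th term up to a uniform error $O(N_l^{-3})$. So for $l\le n$, the number $e_{N_l}(F_n;R)$ does not depend on $n$, and it tends to $\frac12\int_{-R}^R\chi^2$ as $l\to\infty$. This limit is positive because $\chi$ is analytic. Hence $\sum_{N\le N_n}e_N(F_n;R)\gtrsim_Rn$ for large $n$.

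On the other hand, $|\chi(x)|\lesssim\min\{|x|,|x|^{-1}\}$ gives $\norm{F_n}_{L^\infty}\lesssim1$. This settles $C_0$, $L^\infty$, and $H^s_{\ul}$ with $s\le0$. For almost periodic functions, periodize $F_n$ with a very large period. Finally,
\[
\norm{F_n}_{B^s_{p,q}}\lesssim\big\lVert(N_l^{s+2/p})_{l\le n}\big\rVert_{\ell^q}=o(\sqrt n)
\]
in the stated range. Bounded distributional solutions are covered by Lemma~\ref{lem:auto}.
\end{proof}

\end{document}
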